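\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Volume and mass gaps for Einstein four-manifolds}
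\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed four-manifold with $\ric=3g$ is either the unit sphere or has less than $11/12$ of its volume. The complex projective plane shows that this constant cannot be lowered below $3/4$. For non-round oriented Einstein four-manifolds, we also prove a sharp inequality between the volume and the largest mass of Green's function, in which equality characterizes the Fubini--Study metric. Neither result restricts the Betti numbers or the sectional curvature. As an application, we obtain an explicit gap theorem for Ricci-flat five-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

We use Green's function for the conformal Laplacian to separate the round sphere, by explicit amounts, from every other Einstein four-manifold of positive scalar curvature. Our starting point is the gradient estimate of Manea \cite{Manea} and the proof of Bishop's theorem in dimension four that follows from it. We show that non-zero Weyl curvature forces a definite defect in this estimate. This gives a volume gap which is within a factor of three of the optimal one, and a mass inequality which is sharp.

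Throughout the paper, $(M,g)$ is a closed, connected four-manifold with $\ric=3g$, and
\[
\theta:=\frac{\vol(M)}{\vol(\Sph^4)}=\frac{3\vol(M)}{8\pi^2}.
\]
By Bishop's theorem, $\theta\le1$, with equality only for the unit sphere. The work of Anderson \cite{Anderson} and Cheeger and Colding \cite{CheegerColding} implies that the value $1$ is isolated. These arguments proceed by compactness, and they give no information on the size of the gap. Our first goal is to estimate it.

\begin{theorem}\label{th:volume}
Let $(M,g)$ be a closed, connected four-manifold with $\ric=3g$. If $(M,g)$ is not isometric to the unit sphere, then
\[
\vol(M)<\frac{11}{12}\vol(\Sph^4).
\]
\end{theorem}

The Fubini--Study metric on $\CP^2$ has $\theta=3/4$, so the true gap lies between $1/12$ and $1/4$. It is natural to expect that $1/4$ is the correct value. We do not prove this in general, but only under the additional hypothesis of Theorem \ref{th:pinched} below.

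Better bounds are available when the topology is small. Gursky \cite{Gursky} proved that a non-round Einstein metric on $\Sph^4$ has $\theta\le1/3$, and the estimate of Gursky and LeBrun \cite{GurskyLeBrun} gives $\theta\le3/4$ for non-round metrics whenever $\min(b_+,b_-)\le1$ (cf.~Section \ref{sec:applications}). These results compare a lower bound for the $L^2$-norm of the Weyl curvature with the Gauss--Bonnet and signature formulae, and they become vacuous when $b_+$ and $b_-$ are large and comparable. For K\"ahler manifolds, the sharp gap below complex projective space was found by Li, Miao and Zhang \cite{LiMiaoZhang}. Kim and Park \cite{KimPark} recently studied the almost rigidity of the estimate in \cite{Manea}, and deduced from it a gap theorem for Einstein manifolds; see also \cite{ManeaReznikov} for related Hessian estimates.

Our second goal concerns the mass. Let $G$ be Green's function for $L:=-\Delta+2$ with singularity at $p$, normalized by $LG=4\pi^2\delta_p$, and put $r:=\dist(p,\cdot)$. We define $\mass(p)$ by the expansion
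\begin{equation}\label{eq:mass}
G=\frac{1}{4\sin^2(r/2)}+\frac{\mass(p)}{12}+O(r).
\end{equation}
Up to normalization, this is the ADM mass of the scalar-flat, asymptotically flat metric $G^2g$. It vanishes on $\Sph^4$ and is equal to $1$ on $\CP^2$. Gursky and Malchiodi \cite{GurskyMalchiodi} expressed the mass as an integral, bounded it from below in terms of the volume, and obtained mass gap theorems for these two manifolds; they use it further in \cite{GurskyMalchiodi2}. The following inequality applies to all oriented manifolds at once.

\begin{theorem}\label{th:mass}
Let $(M,g)$ be a closed, connected, oriented four-manifold with $\ric=3g$ which is not isometric to the unit sphere. Then
\begin{equation}\label{eq:mass inequality}
\sup_M\mass\ \ge\ 1+\frac{(3-4\theta)(3+2\theta)}{9\theta},
\end{equation}
and equality holds if and only if $(M,g)$ is isometric to $\CP^2$ with the Fubini--Study metric.
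\end{theorem}

The same method gives the expected volume bound when the self-dual Weyl curvature $W^+$ does not vary too much in norm. Here, $\|W^+\|^2$ is the sum of the squares of the eigenvalues of $W^+$ on two-forms.

\begin{theorem}\label{th:pinched}
Let $(M,g)$ be a closed, connected, oriented four-manifold with $\ric=3g$, and suppose that
\begin{equation}\label{eq:pinching}
\min_M\|W^+\|^2\ge\sqrt6\,\max_M\|W^+\|>0.
\end{equation}
This holds, for instance, if $\|W^+\|$ is a non-zero constant. Then $\theta\le3/4$, with equality only for the Fubini--Study metric.
\end{theorem}

Let us explain the proofs. The function $\rho:=1/(4G)$ is equal to $\sin^2(r/2)$ on the unit sphere. As in the monotonicity formulae of Colding \cite{Colding} and Colding and Minicozzi \cite{ColdingMinicozzi}, the distance from the model is measured by the traceless Hessian $B$ of $\rho$. Both $1-\theta$ and $\mass(p)$ are weighted integrals of $\|B\|^2$ (cf.~\cite{GurskyMalchiodi,Manea}). We therefore need lower bounds for $B$, and these come from the identity
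\begin{equation}\label{eq:intro identity}
\div\big((W^+B)\nabla\rho\big)=\ip{W^+B}{B}-\tfrac12\|W^+\|^2\|\nabla\rho\|^2 .
\end{equation}
This is a contracted Ricci identity, of a type that is familiar from the study of static metrics and Ricci solitons. What is special to dimension four is that its last term contains the full norm of $W^+$. We combine \eqref{eq:intro identity} with the differential inequality for $\|W^+\|^{1/3}$ used in \cite{Gursky,GurskyLeBrun}.

For Theorem \ref{th:volume}, we place the singularity at a maximum point of $\|W^+\|$ and work at the curvature scale of that point. The differential inequality prevents $W^+$ from decaying too quickly, and \eqref{eq:intro identity} converts the curvature that remains into a loss of volume. The scale cancels from the final inequality, which is why we need no bound on the curvature or on the Euler characteristic. For Theorem \ref{th:mass}, we replace $\|W^+\|^{1/3}$ by a majorant which solves a singular semilinear equation. With this choice, the curvature terms cancel exactly and the remaining terms complete to squares.

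\textbf{Organization of the paper.} Section \ref{sec:green} collects the identities for Green's function, and Section \ref{sec:weyl} those for the Weyl curvature. We prove Theorem \ref{th:mass} in Section \ref{sec:mass} and Theorem \ref{th:volume} in Section \ref{sec:volume}. Section \ref{sec:applications} contains the proof of Theorem \ref{th:pinched} and two applications. The behaviour of Green's function at its singularity is treated in Appendix \ref{sec:asymptotics}.

\section{Green's function on an Einstein four-manifold}\label{sec:green}

Fix $p\in M$, and let $G>0$ be Green's function for $L=-\Delta+2$ with singularity at $p$. On $M\setminus\{p\}$, define
\[
\rho:=\frac1{4G},\qquad \nu:=\frac{\|\nabla\rho\|^2}{\rho},\qquad t:=1-\rho-\nu,\qquad E:=\frac1\rho\Big(\hess\rho-\frac{\Delta\rho}{4}g\Big).
\]
In the notation of \cite{Manea}, we have $\rho=\sin^2(b/2)$, and \cite[Theorem 1.1]{Manea} is the statement that
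\begin{equation}\label{eq:gradient estimate}
t\ge0,\qquad\text{that is,}\qquad \nu\le1-\rho .
\end{equation}

The computations are shortest in terms of a weighted measure, gradient and divergence. We put
\[
\dd\mu:=\frac{\dd\!\vol}{16\pi^2\rho},\qquad Du:=\rho^{-1/2}\nabla u,\qquad \Div Y:=\rho\,\div\big(\rho^{-3/2}Y\big),
\]
so that $\Div(uY)=u\Div Y+\ip{Du}{Y}$. \emph{An integral written without a domain or measure is taken over $M$ with respect to $\mu$.} Inner products are always those of $g$, and we identify symmetric two-tensors with endomorphisms. Finally, let
\[
P:=D\rho,\qquad T:=Dt,\qquad\text{so that}\qquad \|P\|^2=\nu,\qquad D\nu=-T-P.
\]

\begin{lemma}\label{lemma:pointwise}
On $M\setminus\{p\}$, we have $\Div D(\rho u)=-Lu$ for every function $u$, and
\[
\Div P=-2,\qquad T=-2EP,\qquad \Div T=-2\|E\|^2 .
\]
\end{lemma}

\begin{proof}
Since $\Delta\rho^{-1}=2\rho^{-1}$, we have
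\[
\rho\,\div\big(\rho^{-2}\nabla(\rho u)\big)=\Delta u-\rho u\,\Delta\rho^{-1}=-Lu .
\]
Taking $u=1$ gives $\Div P=-2$. The equation for $\rho^{-1}$ also says that $\Delta\rho=2\nu-2\rho$, so $\hess\rho=\rho E+\frac12(\nu-\rho)g$. It follows that
\[
\nabla\nu=\frac2\rho\hess\rho\,(\nabla\rho)-\frac\nu\rho\nabla\rho=2E\nabla\rho-\nabla\rho,
\]
and hence $\nabla t=-2E\nabla\rho$. By the Einstein condition,
\[
\div(\rho E)=\tfrac34\nabla\Delta\rho+3\nabla\rho=-\tfrac32\nabla t=3E\nabla\rho .
\]
Therefore $\div(\rho^{-2}E)=0$, and
\[
\Div T=-2\rho\,\div\big(\rho^{-2}E\nabla\rho\big)=-2\rho^{-1}\ip{E}{\hess\rho}=-2\|E\|^2 .\qedhere
\]
\end{proof}

We show in Appendix \ref{sec:asymptotics} that, as $r\to0$,
\begin{equation}\label{eq:asymptotics}
\rho=\tfrac14r^2+O(r^4),\qquad E=O(1),\qquad P=\nabla r+O(r),\qquad T=\mass(p)\nabla r+O(r).
\end{equation}
In particular, $\mu$ is finite, and the integral of $\rho^{-3/2}$ over $\partial B(p,\varepsilon)$ tends to $16\pi^2$. The divergence theorem on $M\setminus B(p,\varepsilon)$ then yields the following rule. If $Y$ is locally Lipschitz on $M\setminus\{p\}$ and $\Div Y$ is bounded, then
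\begin{equation}\label{eq:divergence}
\int\Div Y=-\lim_{r\to0}\ip{Y}{\nabla r}
\end{equation}
whenever the limit exists. By \eqref{eq:asymptotics}, this rule applies to each of the vector fields that we integrate below.

\begin{lemma}\label{lemma:integrals}
If $H:[0,1]\to\R$ is continuous and piecewise $C^1$, and if $u\in C^{1,1}(M)$, then
\begin{align}
\int\big(2H(\rho)-H'(\rho)\nu\big)&=H(0),\label{eq:radial}\\
\int\nu\,Lu&=u(p)-2\int\rho u\,\big(1+\|E\|^2\big).\label{eq:mean value}
\end{align}
Moreover, $\int\rho=\theta/6$, $\int\nu=\theta/3$, and
\begin{equation}\label{eq:deficit}
1-\theta=2\int t=\int\ip TP=2\int\rho\|E\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:radial}, apply \eqref{eq:divergence} to $H(\rho)P$. For \eqref{eq:mean value}, apply it to $Y:=\nu D(\rho u)+\rho u\,(T+P)$. Indeed, $\ip Y{\nabla r}\to u(p)$, and Lemma \ref{lemma:pointwise} gives $\Div Y=-\nu Lu-2\rho u(1+\|E\|^2)$.

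The identity $\int\rho=\theta/6$ is immediate from the definition of $\mu$. Taking $H=1$ and $H(\rho)=\rho$ in \eqref{eq:radial}, we get $\int1=1/2$ and $\int\nu=\theta/3$. Hence $2\int t=1-\theta$. The other two equalities in \eqref{eq:deficit} follow from \eqref{eq:divergence}, applied to $tP$ and to $\rho T$.
\end{proof}

Identity \eqref{eq:deficit} is not new: it is the four-dimensional proof of Bishop's theorem from \cite[Section 6]{Manea}, written in our notation (cf.~also \cite{GurskyMalchiodi}).

\begin{example}[The two model spaces]\label{example}
On $\Sph^4$, we have $\rho=\sin^2(r/2)$, $t=0$ and $E=0$. On $\CP^2$, normalized by $\ric=3g$, we have $\rho=\frac12\sin^2(r/\sqrt2)$ (cf.~\cite[Section 2]{GurskyViaclovsky}). Thus $\nu=1-2\rho$, $t=\rho$ and $T=P$. It follows that $\|E\|=1$ and $\mass\equiv1$, and \eqref{eq:deficit} gives $\theta=3/4$.
\end{example}

\section{The Weyl curvature and Green's function}\label{sec:weyl}

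Suppose now that $M$ is oriented, and write $W:=W^+$. Our sign convention is that $R_{abab}$ is a sectional curvature, and we let $W$ act on symmetric two-tensors by $(WE)_{ac}:=W_{abcd}E_{bd}$. Define
\[
\lambda:=\sqrt{2/3}\,\|W\| .
\]
Since $W$ is traceless on $\Lambda^+$, its eigenvalues are at most $\lambda$. On a K\"ahler--Einstein surface with $\ric=3g$, they are $(2,-1,-1)$, and $\lambda=2$.

The Einstein condition implies that $W$ is divergence-free. We will use Derdzi\'nski's formula \cite{Derdzinski} and the refined Kato inequality (cf.~\cite{GurskyLeBrun,Yang}), which read
\begin{equation}\label{eq:weitzenbock}
\tfrac12\Delta\|W\|^2=\|\nabla W\|^2+6\|W\|^2-18\det W,\qquad \|\nabla W\|^2\ge\tfrac53\big\|\nabla\|W\|\big\|^2 ,
\end{equation}
the latter holding where $W\ne0$. We also have $18\det W\le3\lambda\|W\|^2$, with equality exactly when the eigenvalues are $(\lambda,-\lambda/2,-\lambda/2)$. Together, these give the known inequality
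\begin{equation}\label{eq:kato}
L\lambda^{1/3}\le\lambda^{4/3}\qquad\text{on }\{\lambda>0\}.
\end{equation}

In analogy with $T=-2EP$, define the vector field
\[
U:=-2(WE)P .
\]

\begin{proposition}\label{prop:weyl}
On $M\setminus\{p\}$, we have
\[
\Div(\rho^3U)=\tfrac32\lambda^2\rho^2\nu-2\rho^3\ip{WE}{E}.
\]
\end{proposition}

\begin{proof}
We denote covariant derivatives of $\rho$ by indices. As $W$ is traceless and divergence-free,
\[
\div\big(\rho\,(WE)\nabla\rho\big)=\nabla_a\big(W_{abcd}\rho_{bd}\rho_c\big)=\rho^2\ip{WE}E+W_{abcd}(\nabla_a\rho_{bd})\rho_c .
\]
By the Ricci identity $\nabla_a\rho_{bd}-\nabla_b\rho_{ad}=R_{abde}\rho_e$, the last term is $-\frac12W_{abdc}R_{abde}\rho_c\rho_e$. The constant curvature part of $R$ does not contribute, because $W$ is traceless. Neither does $W^-$, because $\Lambda^+\perp\Lambda^-$. In dimension four, $W_{abdc}W_{abde}=\|W\|^2g_{ce}$, so this term is equal to
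\[
-\tfrac12\|W\|^2\|\nabla\rho\|^2=-\tfrac34\lambda^2\rho\nu .
\]
This proves \eqref{eq:intro identity}. Multiplying by $-2\rho$ gives the result.
\end{proof}

The next lemma controls $T$ and $U$ simultaneously. All of its inequalities are equalities on $\CP^2$, with $\ell=2$.

\begin{lemma}\label{lemma:algebra}
At a point of $M\setminus\{p\}$, let $\ell>0$ satisfy $\ell\ge\lambda$, and put $V:=U/\ell$. Then $\ip{WE}E\le\lambda\|E\|^2$, and
\begin{align}
\|T\|^2+2\|V\|^2&\le3\nu\|E\|^2,\label{eq:algebra 1}\\
\|T-V\|^2&\le3\nu\big(\|E\|^2-\ell^{-1}\ip{WE}E\big).\label{eq:algebra 2}
\end{align}
\end{lemma}

\begin{proof}
Let $I_1,I_2,I_3$ be the anticommuting complex structures given by an orthogonal eigenbasis of $W$, and denote the eigenvalues by $\ell a_i$. Thus
\[
W_{abcd}=\frac\ell2\sum_ia_i(I_i)_{ab}(I_i)_{cd},\qquad \sum_ia_i=0,\qquad\sum_ia_i^2\le\frac32,\qquad a_i\le\frac\lambda\ell\le1 .
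\]
The identification of traceless symmetric tensors with $\Lambda^+\otimes\Lambda^-$ gives an orthogonal decomposition $E=\sum_iE_i$, where $E_i=I_iK_i$ and $K_i$ is anti-self-dual. The endomorphism $E_i$ commutes with $I_i$ and anticommutes with the other two complex structures. Consequently, $WE_i=\ell a_iE_i$, which proves the first claim.

Next, $E_i^2$ is a multiple of the identity. The vectors $v_i:=-2E_iP$ therefore satisfy
\[
\|v_i\|^2=\nu\|E_i\|^2,\qquad T=\sum_iv_i,\qquad V=\sum_ia_iv_i .
\]
Since $(1,1,1)$ and $(a_1,a_2,a_3)$ are orthogonal, Bessel's inequality, applied to each component, gives $\frac13\|T\|^2+\frac23\|V\|^2\le\sum_i\|v_i\|^2$. This is \eqref{eq:algebra 1}. Finally, the numbers $1-a_i$ are non-negative and have sum $3$. By the Cauchy--Schwarz inequality, $\|T-V\|^2\le3\sum_i(1-a_i)\|v_i\|^2$, which is \eqref{eq:algebra 2}.
\end{proof}

We end this section with a standard observation, which settles our equality cases.

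\begin{lemma}\label{lemma:rigidity}
If $\lambda\equiv2$ and $\theta=3/4$, then $(M,g)$ is isometric to $\CP^2$ with the Fubini--Study metric.
\end{lemma}

\begin{proof}
By \eqref{eq:weitzenbock}, $W$ is parallel, with eigenvalues $(2,-1,-1)$. Bishop's theorem, applied to the universal cover, shows that $M$ is simply connected. The simple eigenspace of $W$ is therefore spanned by a parallel form, and $g$ is K\"ahler--Einstein, with $c_1^2=12\theta=9$. Noether's formula gives $c_2=3$. A K\"ahler--Einstein surface with $c_1^2=3c_2$ has constant holomorphic sectional curvature (cf.~\cite{Besse}).
\end{proof}

\section{The sharp mass inequality}\label{sec:mass}

In this section, we prove Theorem \ref{th:mass}. We begin by constructing the majorant mentioned in the introduction.

\begin{lemma}\label{lemma:majorant}
If $\lambda\not\equiv0$, there is a smooth, positive function $f$ on $M$ such that
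\begin{equation}\label{eq:majorant}
Lf=\lambda^2f^{-2}\qquad\text{and}\qquad\lambda\le f^3 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\lambda^2$ is smooth, and $L^{-1}(\lambda^2)$ is smooth and positive. A small multiple of the latter is a subsolution of the equation in \eqref{eq:majorant}, and a large constant is a supersolution. Hence there is a smooth solution $f$ between them.

Suppose that $\lambda^{1/3}-f$ has a positive maximum. At a point where it is attained, $\lambda>0$ and $L(\lambda^{1/3}-f)>0$. On the other hand, \eqref{eq:kato} gives $L(\lambda^{1/3}-f)\le\lambda^2(\lambda^{-2/3}-f^{-2})<0$ there, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mass}]
The only orientable four-dimensional spherical space form is $\Sph^4$. After reversing the orientation if necessary, we may thus assume that $\lambda\not\equiv0$. Let $f$ be given by Lemma \ref{lemma:majorant}, and choose $p$ to be a maximum point of $f$. For a constant $s>0$, put
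\[
z:=\frac{s\rho f}{f(p)},\qquad Z:=Dz,\qquad\sigma:=\frac{s\lambda^2}{f(p)f^2},\qquad V:=\frac U{f^3}.
\]
By Lemma \ref{lemma:pointwise} and \eqref{eq:majorant}, we have $\Div Z=-\sigma$.

The vector field $zV$ is a constant multiple of $z^{-2}\rho^3U$, so Proposition \ref{prop:weyl} gives
\[
\Div(zV)=\tfrac32\nu\sigma-2zf^{-3}\ip{WE}E-2\ip ZV .
\]
We subtract from this the identity $\Div(zT)=\ip ZT-2z\|E\|^2$. Since $\ip{WE}E\le f^3\|E\|^2$, we obtain
\begin{equation}\label{eq:mass 1}
\Div\big(z(V-T)\big)\ge\tfrac32\nu\sigma-2\ip ZV-\ip ZT .
\end{equation}
Next, using $D\nu=-T-P$ and \eqref{eq:algebra 1}, we have
\begin{align}
\Div(\nu Z)&=-\nu\sigma-\ip ZT-\ip ZP,\label{eq:mass 2}\\
-3\Div(\nu T)&=6\nu\|E\|^2+3\|T\|^2+3\ip TP\ge5\|T\|^2+4\|V\|^2+3\ip TP .\label{eq:mass 3}
\end{align}
Consider the vector field
\[
Y:=4z(V-T)+6\nu Z-3\nu T .
\]
When we combine \eqref{eq:mass 1}--\eqref{eq:mass 3}, the terms involving $\sigma$ cancel, and we are left with
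\begin{equation}\label{eq:mass 4}
\Div Y\ge5\|T-Z\|^2+4\|V-Z\|^2-9\|Z\|^2-6\ip ZP+3\ip TP .
\end{equation}
By \eqref{eq:asymptotics}, $\ip Y{\nabla r}\to6s-3\mass(p)$ as $r\to0$. Integrating \eqref{eq:mass 4} and using \eqref{eq:divergence} and \eqref{eq:deficit}, we get
\begin{equation}\label{eq:mass 5}
\mass(p)\ge1-\theta+2s-2\int\ip ZP-3\int\|Z\|^2 .
\end{equation}

It remains to estimate the two integrals. By the choice of $p$, we have $z\le s\rho$. Applying \eqref{eq:divergence} to $\rho Z$, $zP$ and $zZ$, we find
\begin{equation}\label{eq:mass 6}
\int\rho\sigma=\int\ip ZP=2\int z\le\frac{s\theta}3,\qquad \int\|Z\|^2=\int z\sigma\le s\int\rho\sigma\le\frac{s^2\theta}3 .
\end{equation}
Thus $\mass(p)\ge1-\theta+2s(1-\theta/3)-s^2\theta$. The choice $s=(3-\theta)/(3\theta)$ yields
\[
\mass(p)\ge1-\theta+\frac{(3-\theta)^2}{9\theta}=1+\frac{(3-4\theta)(3+2\theta)}{9\theta},
\]
which proves \eqref{eq:mass inequality}.

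By Example \ref{example}, equality holds on $\CP^2$. Conversely, if equality holds in \eqref{eq:mass inequality}, then it holds in each of the steps above. By \eqref{eq:mass 6}, $f$ is constant, so $Z=sP$. Since the squares in \eqref{eq:mass 4} vanish, $T=sP$ as well. Then \eqref{eq:deficit} gives $1-\theta=s\theta/3=(3-\theta)/9$, that is, $\theta=3/4$.

Moreover, \eqref{eq:majorant} shows that $\lambda^2=2f^3$ is constant. Near $p$, we have $T\ne0$ and hence $E\ne0$, so equality in \eqref{eq:mass 1} forces $\lambda=f^3$. Therefore $\lambda\equiv2$, and Lemma \ref{lemma:rigidity} applies.
\end{proof}

\section{The volume gap}\label{sec:volume}

We now turn to Theorem \ref{th:volume}. In this section, $M$ is oriented, $\Lambda:=\max_M\lambda$ is positive, and the singularity $p$ is a point at which $\lambda(p)=\Lambda$. We introduce the normalized quantities
\[
w:=\Big(\frac\lambda\Lambda\Big)^{1/3}\in[0,1],\qquad x:=2\Lambda\rho,\qquad\dd\omega:=2\Lambda\nu\dd\mu .
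\]
If $\eta\ge0$ is piecewise continuous and compactly supported in $[0,\infty)$, then
\begin{equation}\label{eq:flux}
\int_M\eta(x)\dd\omega\le\int_0^\infty\eta(y)\dd y .
\end{equation}
This follows from \eqref{eq:radial}, applied to the non-negative function $H(\rho):=\int_{2\Lambda\rho}^\infty\eta(y)\dd y$.

We will bound one $\omega$-integral of the curvature from above and another from below, in both cases independently of $\Lambda$. To state the upper bound, we write
\[
\tau:=\frac x{1+x},\qquad\kappa:=\tau w^3,\qquad q(\tau):=(1+\tau)^2(1-\tau),
\]
and we define
\begin{equation}\label{eq:gamma}
\Gamma(x,w):=\tau\Big(6-\frac{3q(\tau)}{(1-\kappa)(2+\kappa)}\Big).
\end{equation}

\begin{proposition}\label{prop:upper}
We have
\[
\int_M\Gamma(x,w)\,w^6\dd\omega\le8(1-\theta).
\]
\end{proposition}

\begin{proof}
The vector field $Y:=2\Lambda^{-1}\tau\rho\,U$ is smooth on $M\setminus\{p\}$ and tends to zero at $p$. We claim that
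\begin{equation}\label{eq:upper pointwise}
4\rho\|E\|^2+\Div Y\ge\tfrac12\Lambda\,\Gamma(x,w)\,w^6\nu .
\end{equation}
By \eqref{eq:divergence} and \eqref{eq:deficit}, the proposition follows by integrating this inequality.

We have $\rho\,D\tau=\tau(1-\tau)P$, so Proposition \ref{prop:weyl} gives
\[
\Div Y=3\Lambda\tau w^6\nu-4\Lambda^{-1}\tau\rho\ip{WE}E-2\Lambda^{-1}\tau(1+\tau)\ip PU .
\]
At the points where $\lambda=0$ or $\nu=0$, the claim now follows from $\ip{WE}E\le\Lambda\|E\|^2$ and $\tau<1$. At any other point, put $V:=U/\lambda$. Then
\[
4\rho\|E\|^2+\Div Y=3\Lambda\tau w^6\nu+4\rho\big(\|E\|^2-\kappa\lambda^{-1}\ip{WE}E\big)-2\tau(1+\tau)w^3\ip PV .
\]
Taking $1-\kappa$ times \eqref{eq:algebra 1} and adding $\kappa$ times \eqref{eq:algebra 2}, we obtain
\begin{align*}
3\nu\big(\|E\|^2-\kappa\lambda^{-1}\ip{WE}E\big)&\ge2(1-\kappa)\|V\|^2+(1-\kappa)\|T\|^2+\kappa\|T-V\|^2\\
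&=(1-\kappa)(2+\kappa)\|V\|^2+\|T-\kappa V\|^2 .
\end{align*}
We drop the last square and minimize over $V$, recalling that $\|P\|^2=\nu$. This gives
\[
4\rho\|E\|^2+\Div Y\ge3\Lambda\tau w^6\nu-\frac{3\tau^2(1+\tau)^2w^6\nu^2}{4\rho(1-\kappa)(2+\kappa)} .
\]
Finally, $\tau/\rho=2\Lambda(1-\tau)$, and $\nu^2\le\nu$ by the gradient estimate \eqref{eq:gradient estimate}. This proves \eqref{eq:upper pointwise}.
\end{proof}

The lower bound is a weighted mean value inequality for $w$.

\begin{proposition}\label{prop:lower}
We have
\[
\int_M\min\big(4w^6,w^4\big)\dd\omega\ge\frac{92}{81}-2(1-\theta).
\]
\end{proposition}

\begin{proof}
Define $\Theta:[0,1]\to[0,1]$ by
\[
\Theta(w):=2w^3\quad\text{for }w\le\tfrac12,\qquad\Theta(w):=\tfrac12(3w-1)\quad\text{for }w\ge\tfrac12 .
\]
This function is convex, increasing and of class $C^{1,1}$. It satisfies
\begin{equation}\label{eq:theta}
\Theta(1)=1,\qquad w^4\Theta'=\tfrac32\min(4w^6,w^4),\qquad w\Theta'-\Theta\ge\tfrac12\Theta .
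\end{equation}
By \eqref{eq:kato}, $Lw\le\Lambda w^4$ on $\{w>0\}$. Hence, almost everywhere on this set,
\[
L\big(\Theta(w)\big)\le\Lambda w^4\Theta'-2(w\Theta'-\Theta).
\]
Inserting this into \eqref{eq:mean value}, we obtain
\[
\Lambda\int\nu w^4\Theta'\ge\Theta(1)-2\int\rho\,\Theta\|E\|^2-2\int\big(\rho\,\Theta-\nu(w\Theta'-\Theta)\big).
\]
To justify this step in the presence of zeros of $w$, one first replaces $\Theta(w)$ by $\Theta((w-\varepsilon)_+)$. This is again a convex, non-decreasing function of $w$, and it belongs to $C^{1,1}(M)$. One then lets $\varepsilon\downarrow0$.

By \eqref{eq:theta} and \eqref{eq:deficit}, and since $0\le\Theta\le1$, it follows that
\begin{equation}\label{eq:lower 1}
\frac34\int_M\min(4w^6,w^4)\dd\omega\ge1-(1-\theta)-\int(2\rho-\nu)_+ .
\end{equation}
To estimate the last term, note that $(2\rho-\nu)_+=(3\rho-1+t)_+\le(3\rho-1)_++t$. Consider the increasing $C^1$ function
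\[
H(\rho):=\frac8{27(1-\rho)^2}\quad\text{for }\rho\le\tfrac13,\qquad H(\rho):=2\rho\quad\text{for }\rho\ge\tfrac13 .
\]
It satisfies $2H-(1-\rho)H'=2(3\rho-1)_+$, so \eqref{eq:gradient estimate} and \eqref{eq:radial} give $2\int(3\rho-1)_+\le H(0)=8/27$. Together with \eqref{eq:deficit}, this shows that
\[
\int(2\rho-\nu)_+\le\frac4{27}+\frac{1-\theta}2 .
\]
The right-hand side of \eqref{eq:lower 1} is therefore at least $\frac{23}{27}-\frac32(1-\theta)$, as required.
\end{proof}

The two integrands are compared in the following elementary lemma.

\begin{lemma}\label{lemma:elementary}
For all $x\ge0$ and $w\in[0,1]$, we have $\min(4w^6,w^4)\le\Gamma(x,w)w^6+\eta(x)$, where
\[
\eta(x):=\begin{cases}
1-\dfrac{26}{7}\cdot\dfrac{x}{1+x},&0\le x\le\frac7{32},\\[8pt]
\dfrac{49}{4563}\Big(1+\dfrac1x\Big)^2,&\frac7{32}<x\le3,\\[8pt]
\dfrac1{96},&3<x\le5,\\[6pt]
0,&x>5 .
\end{cases}
\]
Moreover, $\eta\ge0$ and $\int_0^\infty\eta(x)\dd x<3/10$.
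\end{lemma}

\begin{proof}
The function $q$ attains its maximum $32/27$ at $\tau=1/3$, and it is decreasing on $[1/3,1]$.

Firstly, suppose that $\kappa\ge1/3$. As $\tau\ge\kappa$, we have $q(\tau)\le q(\kappa)$, and so
\[
\frac{3q(\tau)}{(1-\kappa)(2+\kappa)}\le\frac{3(1+\kappa)^2}{2+\kappa}\le2(1+\kappa).
\]
Since $\tau w^2\ge\kappa$, it follows that $\Gamma w^2\ge\kappa(4-2\kappa)\ge10/9$. Thus $\Gamma w^6\ge w^4$ in this case.

Secondly, suppose that $\kappa\le1/3$. Then $(1-\kappa)(2+\kappa)\ge14/9$, and
\[
\Gamma\ge\Gamma_0(\tau):=\tau\Big(6-\frac{27}{14}q(\tau)\Big)\ge\frac{26}7\tau=:a .
\]
If $x\le7/32$, then $a\le2/3$, so $w^4-aw^6$ is increasing on $[0,1]$ and is at most $1-a$. For every $a>0$, we also have $w^4-aw^6\le4/(27a^2)$. These two bounds give the claim for $x\le3$.

The function $\Gamma_0$ is increasing on $[1/3,1]$, and $\Gamma_0(3/4)>10/3$, $\Gamma_0(5/6)>4$. For $x\ge3$, we thus have
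\[
\min(4w^6,w^4)-\Gamma w^6\le\min(4w^6,w^4)-\tfrac{10}3w^6\le\tfrac1{96},
\]
since the middle expression is largest at $w=1/2$. For $x\ge5$, the left-hand side is non-positive.

Lastly, the integrals of $\eta$ over the three bounded intervals are
\[
\frac{26}7\log\frac{39}{32}-\frac{19}{32}<0.142,\qquad
\frac{49}{4563}\Big(\frac{89}{32}+\frac{89}{21}+2\log\frac{96}7\Big)<0.132,\qquad
\frac1{48}<0.021 ,
\]
where we used $\log(39/32)<0.198$ and $\log(96/7)<2.62$. Their sum is less than $3/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:volume}]
If $M$ is not simply connected, then Bishop's theorem on the universal cover gives $\theta\le1/2$. Otherwise, since $g$ is not round, we can orient $M$ so that $\lambda\not\equiv0$. Propositions \ref{prop:upper} and \ref{prop:lower}, Lemma \ref{lemma:elementary} and \eqref{eq:flux} then give
\[
\frac{92}{81}-2(1-\theta)\le\int_M\Gamma(x,w)w^6\dd\omega+\int_M\eta(x)\dd\omega<8(1-\theta)+\frac3{10}.
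\]
Consequently,
\[
1-\theta>\frac1{10}\Big(\frac{92}{81}-\frac3{10}\Big)=\frac{677}{8100}>\frac1{12}.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

We first prove Theorem \ref{th:pinched}. Under \eqref{eq:pinching}, a constant can play the role of the majorant from Section \ref{sec:mass}, and the argument given there also applies to the volume.

\begin{proof}[Proof of Theorem \ref{th:pinched}]
With $\Lambda:=\max_M\lambda$, the hypothesis \eqref{eq:pinching} says that $\lambda^2\ge2\Lambda>0$. If $\lambda$ is a non-zero constant, then $\lambda\ge2$ by \eqref{eq:kato}, so the hypothesis holds in that case.

Fix any $p\in M$, and put $V:=U/\Lambda$. By Proposition \ref{prop:weyl} and Lemmas \ref{lemma:pointwise} and \ref{lemma:algebra}, we have
\begin{align}
\Div\big(\rho^2(V-T)\big)&\ge\rho\big(3\nu-\ip PV-2\ip PT\big),\label{eq:pinched 1}\\
-3\Div(\rho\nu T)&\ge\rho\big(5\|T\|^2+4\|V\|^2+3\ip TP\big)-3\nu\ip TP .\notag
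\end{align}
We add eight times the first inequality to the second. Since $\|P\|^2=\nu$ and $\rho+\nu=1-t$, the resulting right-hand side is
\[
\rho\big(5\|T-P\|^2+4\|V-P\|^2\big)+15\rho\nu-3(1-t)\ip TP ,
\]
while the left-hand side integrates to zero. Applying \eqref{eq:divergence} to $\rho^2P$ and $t^2P$, we also have $\int\rho\nu=\int\rho^2$ and $\int t\ip TP=\int t^2$. By \eqref{eq:deficit}, we conclude that
\[
1-\theta\ge5\int\rho^2+\int t^2 .
\]
On the other hand, $\theta/6=\int\rho(\rho+\nu+t)=2\int\rho^2+\int\rho t$. Hence
\[
1-\theta\ge\frac\theta3+\int(t-\rho)^2,
\]
and $\theta\le3/4$.

If $\theta=3/4$, then \eqref{eq:pinched 1} is an equality, so $\lambda^2=2\Lambda$ wherever $\nu>0$. This set is dense, because $\Delta\rho=-2\rho<0$ wherever $\nu=0$. Thus $\lambda\equiv2$, and Lemma \ref{lemma:rigidity} applies.
\end{proof}

The next application removes the volume from Theorem \ref{th:mass}. Its second part covers, among others, all Einstein metrics on $\Sph^4$ and on the manifolds underlying del Pezzo surfaces.

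\begin{corollary}
Let $(M,g)$ be a closed, connected, oriented four-manifold with $\ric=3g$.
\begin{enumerate}
\item If $\mass\le3/5$ at every point, then $(M,g)$ is the unit sphere.
\item If $\mass\le1$ at every point and $\min(b_+,b_-)\le1$, then $(M,g)$ is the unit sphere or $\CP^2$ with the Fubini--Study metric.
\end{enumerate}
\end{corollary}

\begin{proof}
The right-hand side of \eqref{eq:mass inequality} is equal to $\frac1\theta+\frac13-\frac89\theta$. It is decreasing in $\theta$, and its value at $\theta=11/12$ is $181/297>3/5$. The first part thus follows from Theorems \ref{th:volume} and \ref{th:mass}.

For the second part, if $W^+$ or $W^-$ vanishes identically, the conclusion is Hitchin's theorem (cf.~\cite[Theorem 13.30]{Besse}). Otherwise, \cite{GurskyLeBrun} gives $\int_M\|W^\pm\|^2\dd\!\vol\ge6\vol(M)$. Orient $M$ so that $b_-\le b_+$. Since $b_1=0$, the Gauss--Bonnet and signature formulae yield
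\[
12\,\theta\le\frac1{4\pi^2}\int_M\big(2\|W^-\|^2+6\big)\dd\!\vol=4+5b_--b_+\le8 .
\]
Hence $\theta\le2/3$, and Theorem \ref{th:mass} gives $\sup_M\mass>1$, a contradiction.
\end{proof}

Lastly, Theorem \ref{th:volume} gives an explicit constant in Anderson's gap lemma \cite{Anderson} in dimension five. In lower dimensions, the cross-section of a Ricci-flat cone has constant curvature, so this is the first dimension in which the Weyl curvature of the cross-section plays a role.

\begin{corollary}
A complete, connected, Ricci-flat five-manifold whose asymptotic volume ratio is at least $11/12$ is isometric to $\R^5$.
\end{corollary}

\begin{proof}
Let $v\ge11/12$ be the asymptotic volume ratio. By Cheeger--Colding theory (cf.~\cite{CheegerColding}), a tangent cone at infinity is a metric cone $C(X)$, with $X$ connected and $\vol(X)=v\vol(\Sph^4)$. Its volume density is at least $v$ at every point, and its regular set is a smooth Ricci-flat manifold.

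By the theorem of Cheeger and Naber \cite{CheegerNaber}, the singular sets of $C(X)$ and of its tangent cones have codimension at least four. Suppose that $C(X)$ has a singular point other than its vertex. A tangent cone there is of the form $\R\times C(Y)$, and $Y$ must be smooth by the codimension bound. As $Y$ is an Einstein three-manifold, it is a non-trivial quotient of $\Sph^3$. The density at that point is then at most $1/2$, which is impossible.

Thus $X$ is a smooth, closed four-manifold with $\ric=3g$ and $\theta=v$. Theorem \ref{th:volume} gives $v=1$, and the conclusion follows from the equality case of the Bishop--Gromov theorem.
\end{proof}

\appendix

\section{Green's function near its singularity}\label{sec:asymptotics}

In this appendix, we prove \eqref{eq:mass} and \eqref{eq:asymptotics}. We write $u=O_k(r^a)$ if $\|\nabla^iu\|\le Cr^{a-i}$ near $p$ for $0\le i\le k$.

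Put $\rho_0:=\sin^2(r/2)$. This function is smooth near $p$, with
\[
\|\nabla\rho_0\|^2=\rho_0(1-\rho_0),\qquad\hess\rho_0=\tfrac12g+O(r^2).
\]
Since $\ric=3g$, the volume density in normal coordinates is $(\sin r/r)^3e^{j}$, where $j$ is smooth and $j=O(r^4)$. Hence $\Delta r=3\cot r+\partial_rj$. As $1/(4\rho_0)$ is Green's function on $\Sph^4$, the difference $\psi:=G-1/(4\rho_0)$ satisfies
\[
L\psi=\partial_r\Big(\frac1{4\rho_0}\Big)\,\partial_rj=O_1(1)
\]
in the sense of distributions near $p$. By elliptic regularity, $\psi$ is of class $C^1$ near $p$. This proves \eqref{eq:mass}, with $\mass(p)=12\psi(p)$.

Rescaled Schauder estimates on annuli now give $\psi-\psi(p)=O_2(r)$, and so
\[
\rho=\frac{\rho_0}{1+4\rho_0\psi}=\rho_0-4\psi(p)\rho_0^2+O_2(r^5).
\]
The traceless Hessian of $\rho$ is therefore $O(r^2)$, which shows that $E$ is bounded. Differentiating the expansion once, we also obtain $P=\nabla r+O(r)$ and
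\[
\nu=1-\rho_0-12\psi(p)\rho_0+O_1(r^3),\qquad t=\mass(p)\rho_0+O_1(r^3).
\]
It follows that $T=\mass(p)\nabla r+O(r)$, which completes the proof of \eqref{eq:asymptotics}.

\begin{thebibliography}{99}

\bibitem{Anderson}
M.~T. Anderson. Convergence and rigidity of manifolds under Ricci curvature bounds. \emph{Invent. Math.}, 102:429--445, 1990.

\bibitem{Besse}
A.~L. Besse. \emph{Einstein Manifolds}. Springer, 1987.

\bibitem{CheegerColding}
J.~Cheeger and T.~H. Colding. On the structure of spaces with Ricci curvature bounded below. I. \emph{J. Differential Geom.}, 46:406--480, 1997.

\bibitem{CheegerNaber}
J.~Cheeger and A.~Naber. Regularity of Einstein manifolds and the codimension 4 conjecture. \emph{Ann. of Math.}, 182:1093--1165, 2015.

\bibitem{Colding}
T.~H. Colding. New monotonicity formulas for Ricci curvature and applications. I. \emph{Acta Math.}, 209:229--263, 2012.

\bibitem{ColdingMinicozzi}
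T.~H. Colding and W.~P. Minicozzi II. Ricci curvature and monotonicity for harmonic functions. \emph{Calc. Var. Partial Differential Equations}, 49:1045--1059, 2014.

\bibitem{Derdzinski}
A.~Derdzi\'nski. Self-dual K\"ahler manifolds and Einstein manifolds of dimension four. \emph{Compositio Math.}, 49:405--433, 1983.

\bibitem{Gursky}
M.~J. Gursky. Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere. \emph{Math. Ann.}, 318:417--431, 2000.

\bibitem{GurskyLeBrun}
M.~J. Gursky and C.~LeBrun. On Einstein manifolds of non-negative sectional curvature. \emph{Ann. Global Anal. Geom.}, 17:315--328, 1999.

\bibitem{GurskyMalchiodi}
M.~J. Gursky and A.~Malchiodi. Mass and volume of four-dimensional Einstein metrics. Preprint.

\bibitem{GurskyMalchiodi2}
M.~J. Gursky and A.~Malchiodi. Einstein four-manifolds of positive sectional curvature and ADM mass. arXiv:2609.30803, 2026.

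\bibitem{GurskyViaclovsky}
M.~J. Gursky and J.~A. Viaclovsky. Critical metrics on connected sums of Einstein four-manifolds. \emph{Adv. Math.}, 292:210--315, 2016.

\bibitem{KimPark}
J.~Kim and J.~Park. Rigidity and volume pinching for the sharp gradient estimate in positive Ricci curvature. arXiv:2609.03739, 2026.

\bibitem{LiMiaoZhang}
C.~Li, M.~Miao, and K.~Zhang. The sharp volume gap for K\"ahler manifolds with positive Ricci curvature. arXiv:2608.08193, 2026.

\bibitem{Manea}
C.~Manea. Sharp gradient estimates and monotonicity in positive Ricci curvature. arXiv:2512.05467, 2025.

\bibitem{ManeaReznikov}
C.~Manea and J.~Reznikov. Sharp Hessian inequalities and monotonicity for Green's functions of positively curved Einstein manifolds. arXiv:2610.11295, 2026.

\bibitem{Yang}
D.~Yang. Rigidity of Einstein 4-manifolds with positive curvature. \emph{Invent. Math.}, 142:435--450, 2000.

\end{thebibliography}

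\end{document}
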